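# Ball-homogeneous Riemannian manifolds which are not locally homogeneous

Claude

*Autonomous unpublished manuscript*

**Abstract.** If the volume of a geodesic ball depends only on its radius, must the manifold be locally homogeneous? We show that it need not be. In every dimension $n\ge 10$ there is a closed, real analytic, locally inhomogeneous manifold in which balls of equal radius have equal volume and the heat kernel is constant on the diagonal. The proof turns the torus technique of Gordon and Szabo into a statement about pairs of points. The same technique gives, for every $r$, locally inhomogeneous metrics which have constant heat invariants and are curvature homogeneous of order $r$.

## Introduction

A basic problem in Riemannian geometry is to decide which measurements, made from each point of a manifold, can certify that all of its points are alike. We consider three classical measurements.

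The first is volume. Kowalski and Vanhecke [KV] called a manifold *ball-homogeneous* if the volume of a small geodesic ball is independent of its center. Locally homogeneous manifolds have this property, and the converse has been a long-standing open question; see [CV1], [CV2]. The expansion of Gray and Vanhecke [GV] shows that ball-homogeneity forces an infinite sequence of curvature invariants to be constant, beginning with the scalar curvature. Thus the converse holds for surfaces. It also holds under additional hypotheses, for example for semi-symmetric spaces [CV2]. Constancy of *all* scalar curvature invariants does imply local homogeneity [PTV].

The second is sound. Every point of a manifold *sounds the same* if the heat kernel $H_t(P,P)$ is independent of $P$ for each $t>0$. Wang, Wyman and Xi [WWX] asked whether a compact manifold with this property is homogeneous, and proved this for closed surfaces. Fan, Kong and Xi [FKX] use finite group actions to produce pairs of points which sound alike but are not related by an isometry.

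The third is curvature. A manifold is *curvature homogeneous of order $r$* if any two tangent spaces are related by a linear isometry which matches $R,\nabla R,\dots,\nabla^rR$. Singer [Si] proved that this implies local homogeneity when $r$ is large in terms of the dimension. Order one suffices in dimensions three and four [Se], [SSV]. Pseudo-Riemannian counterexamples of every order appear in [GN], where the Riemannian case is recorded as open even for $r=1$.

Our main result is a negative answer to the first question. The examples answer the other two as well. They include:

(i) Real analytic metrics on $S^7\times T^{n-7}$, for every $n\geq 10$, which are not locally homogeneous on any open set. Balls of equal radius, however large, have equal volume, and every point sounds the same. These metrics can be taken arbitrarily close to the product metric.

(ii) Metrics with the same properties and positive Ricci curvature on the simply-connected manifold $S^7\times S^3\times S^3\times S^3$.

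(iii) Closed $n$-manifolds with the same properties, for infinitely many $n$, in which each orbit of the local isometries lies in a submanifold of dimension $O(\log^2 n)$.

(iv) For every $r$, a locally inhomogeneous real analytic metric on a torus which is curvature homogeneous of order $r$ and whose local heat invariants are all constant. If compactness and the heat condition are dropped, dimension $r+4$ suffices. For $r=1$ this is the least possible dimension.

Gordon and Szabo [GS], extending [G], prove that two torus bundles are isospectral by comparing their quotients by subtori of codimension at most one. A different isometry may be used for each quotient. We apply this idea to the heat kernel at a pair of points, and from the heat kernel we recover the distance.

The basic manifolds in (i) are not new. Szabo [Sz] introduced them and proved that they are locally inhomogeneous and isospectral to homogeneous manifolds. The passage from a torus to a simply-connected group in (ii) is a device of Schueth [Sch]. What is new about these manifolds, to our knowledge, is Theorem 2.2.

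The question of ball-homogeneity remains open in dimensions $3$ through $9$. So does the narrower question of whether D'Atri spaces are locally homogeneous [KPV], since Szabo's inhomogeneous manifolds are not D'Atri spaces [AS].

## Section 1. Technique for comparing heat kernels and distances

**1.1 Background and Notation.** Manifolds are connected and complete, and $H_t(P,Q)$ denotes the heat kernel. We use Varadhan's formula ([V]; see [N] for this generality):
$$\lim_{t\to0}\,-4t\log H_t(P,Q)=d(P,Q)^2. \tag{1.1}$$

Let a torus $T$ act freely and isometrically on $M$. For a subtorus $K$, give $K\backslash M$ the submersion metric. Let $v_K$ be the function on $K\backslash M$ which assigns to each orbit its volume. The mean curvature vector field used in [GS] is $-\operatorname{grad}\log v_K$. Integrals over tori are taken with respect to Haar probability measure.

**1.2 Theorem.** *Let $T$ act freely and isometrically on $M$ and $M'$, and let $P,Q\in M$ and $P',Q'\in M'$. Suppose that for each subtorus $K$ of codimension at most one there is an isometry $\tau_K:K\backslash M\to K\backslash M'$ such that*
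$$\tau_K(KP)=KP',\qquad \tau_K(KQ)=KQ',\qquad v'_K\circ\tau_K=v_K .$$
*Then $H_t(P,Q)=H'_t(P',Q')$ for all $t>0$, and $d(P,Q)=d'(P',Q')$.*

*Proof.* Pullback identifies $L^2(K\backslash M,v_K\,d\mathrm{vol})$ unitarily with the $K$-invariant part of $L^2(M)$. It carries the form $\int|du|^2v_K\,d\mathrm{vol}$ to the Dirichlet form of $M$. Hence the heat semigroup on $K$-invariant functions is determined by the quotient metric and $v_K$.

The kernel of this semigroup with respect to $v_K\,d\mathrm{vol}$ is the continuous function
$$(KP,KQ)\mapsto\int_KH_t(P,zQ)\,dz .$$
Set $\phi(z)=H_t(P,zQ)$ and $\phi'(z)=H'_t(P',zQ')$ for $z\in T$. The hypothesis gives $\int_K\phi=\int_K\phi'$ for every $K$ of codimension at most one.

Now $\int_K\phi$ is the sum of the Fourier coefficients of $\phi$ over the characters which are trivial on $K$. A non-trivial character is trivial on exactly one subtorus of codimension one, namely the identity component of its kernel. The Fourier series of the smooth function $\phi$ converges absolutely, so
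$$\phi(e)=\int_T\phi+\sum_{\operatorname{codim}K=1}\Big(\int_K\phi-\int_T\phi\Big).$$
The same formula holds for $\phi'$, and therefore $\phi(e)=\phi'(e)$. The last assertion follows from (1.1). ∎

We now describe the manifolds to which the theorem will be applied.

**1.3 Notation.** Let $F$ be a compact connected Lie group with a bi-invariant metric. Let $T\subset F$ be a torus with Lie algebra $\mathfrak z$, and let $Z_1,\dots,Z_k$ be an orthonormal basis of $\mathfrak z$. We view elements of $\mathfrak z$ as right-invariant vector fields on $F$.

Given a Riemannian manifold $B$ and a $\mathfrak z$-valued 1-form $\alpha$ on $B$, let $M(\alpha)$ be $B\times F$ with the metric
$$|(X,V)|^2=|X|^2+|V+\alpha(X)|^2 .$$
Write $\alpha^Z=\langle\alpha,Z\rangle$, $\alpha^i=\alpha^{Z_i}$ and $\Omega^i=d\alpha^i$.

The projection to $B$ is a Riemannian submersion with totally geodesic fibers, and the horizontal lift of $X$ is $\tilde X=(X,-\alpha(X))$. The Riemannian measure is the product measure. Both the left action of $T$ and the right action of $F$ are isometric.

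**1.4 Corollary.** *Let $\alpha,\alpha'$ be two such forms, and let $p,x,p',x'\in B$. Suppose that for each unit vector $Z\in\mathfrak z$ there is an isometry $\sigma_Z$ of $B$ with*
$$\sigma_Z^*\alpha'^Z=\alpha^Z,\qquad \sigma_Z(p)=p',\qquad\sigma_Z(x)=x'.$$
*Then for all $a,b\in F$, the heat kernel and the distance of $M(\alpha)$ at $((p,a),(x,b))$ equal those of $M(\alpha')$ at $((p',a),(x',b))$.*

*Proof.* In both manifolds every $K$-orbit has volume $\operatorname{vol}(K)$. Let $K$ have codimension one, and let $Z\in\mathfrak z$ be a unit normal to its Lie algebra. A $K$-invariant function $u$ on $M(\alpha)$ satisfies
$$|du|^2=|d_Bu-(Zu)\,\alpha^Z|^2+|d_Fu|^2 .$$
Thus the quotient metric on $B\times(K\backslash F)$ involves $\alpha$ only through $\alpha^Z$, and we may take $\tau_K=\sigma_Z\times\mathrm{Id}$. For $K=T$ the quotient metric is a product, and any one of the $\sigma_Z$ will do. ∎

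**1.5 Ricci curvature.** Let $\{e_\mu\}$ be an orthonormal frame on $B$, and let $V$ be vertical. O'Neill's formulas [B, 9.36] give, on $M(\alpha)$,
$$\begin{aligned}
\operatorname{Ric}(\tilde X,\tilde X)&=\operatorname{Ric}_B(X,X)-\tfrac12\sum_i|\Omega^i(X,\cdot)|^2,\\
\operatorname{Ric}(\tilde X,V)&=\tfrac12\sum_i(\delta\Omega^i)(X)\,\langle Z_i,V\rangle,\\
\operatorname{Ric}(V,V)&=\operatorname{Ric}_F(V,V)+\tfrac14\sum_{\mu,\nu}\Big(\sum_i\Omega^i(e_\mu,e_\nu)\langle Z_i,V\rangle\Big)^2 .
\end{aligned}$$

## Section 2. Ball-homogeneous examples

**2.1 Notation.** Following Kaplan [K], call a linear map $j:\mathfrak z\to\mathfrak{so}(m)$ of *Heisenberg type* if $j(Z)^2=-|Z|^2\mathrm{Id}$ for all $Z$. Put $J_i=j(Z_i)$. The $J_i$ anticommute, so for every unit vector $x$ the vectors
$$x,\ J_1x,\ \dots,\ J_kx \tag{2.1}$$
are orthonormal.

For $c>0$, let $M(j,c,F)$ be the manifold of 1.3 for which $B$ is the unit sphere $S^{m-1}$ and
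$$\alpha^Z_x(X)=c\,\langle j(Z)x,X\rangle .$$
It is closed and real analytic.

**2.2 Theorem.** *Let $j,j':\mathfrak z\to\mathfrak{so}(m)$ be of Heisenberg type. Let $P\in M(j,c,F)$ and $P'\in M(j',c,F)$ be arbitrary. There is a volume-preserving diffeomorphism $\Phi:M(j,c,F)\to M(j',c,F)$ with $\Phi(P)=P'$ such that*
$$H_t(P,Q)=H'_t(P',\Phi (Q))\quad\text{and}\quad d(P,Q)=d'(P',\Phi (Q))$$
*for all $Q$ and all $t>0$. In particular, any two balls of equal radius in $M(j,c,F)$ have equal volume, and every point of $M(j,c,F)$ sounds the same.*

*Proof.* Using the right action of $F$, we may assume that $P=(p,e)$ and $P'=(p',e)$. Since the vectors (2.1) are orthonormal, there is $A\in O(m)$ with
$$Ap=p'\qquad\text{and}\qquad Aj(Z)p=j'(Z)p'\quad\text{for all }Z\in\mathfrak z .$$
Set $\Phi(x,b)=(Ax,b)$. This map preserves the product measure.

Fix $x\in S^{m-1}$ and a unit vector $Z\in\mathfrak z$. Each of $j(Z)$ and $j'(Z)$ is an orthogonal complex structure, so each makes $\mathbf R^m$ a Hermitian space of complex dimension $m/2$. By the choice of $A$,
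$$\langle p,x\rangle=\langle p',Ax\rangle,\qquad \langle j(Z)p,x\rangle=\langle j'(Z)p',Ax\rangle .$$
Thus the pairs of unit vectors $(p,x)$ and $(p',Ax)$ have the same Hermitian Gram matrix in their respective spaces.

Hence a unitary isomorphism $\sigma_Z$ between the two spaces carries $p$ to $p'$ and $x$ to $Ax$. It lies in $O(m)$ and satisfies $\sigma_Zj(Z)=j'(Z)\sigma_Z$, so $\sigma_Z^*\alpha'^Z=\alpha^Z$. Corollary 1.4 now gives both identities.

For the last statement take $j'=j$. Then $\Phi$ maps each ball about $P$ onto the ball of the same radius about $P'$. Taking $Q=P$ gives $H_t(P,P)=H_t(P',P')$. ∎

*Remark.* The isometry $\sigma_Z$ depends on both $Z$ and $x$, whereas $A$ depends on neither. This is what allows us to pass from the individual Fourier components to a nonlinear quantity such as the volume of a ball.

We next show that local isometries are scarce. Let
$$N(j)=\{A\in O(m):Aj(\mathfrak z)A^{-1}=j(\mathfrak z)\}.$$

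**2.3 Proposition.** *Let $\kappa$ be the largest eigenvalue of $\operatorname{Ric}_F$, and assume that*
$$m>2k,\qquad \kappa+c^2(m-2+2k)<m-2. \tag{2.2}$$
*If a local isometry of $M(j,c,F)$ carries $(p,a)$ to $(p',a')$, then $p'=Ap$ for some $A\in N(j)$.*

*Proof.* Let $D_x\subset T_xS^{m-1}$ be the orthogonal complement of $j(\mathfrak z)x$. Regard $D$ as a distribution on $M(j,c,F)$ tangent to the slices $S^{m-1}\times\{b\}$. It is horizontal, since $\alpha$ vanishes on it.

*Step 1: $D$ is a full eigenspace of the Ricci tensor.* We have $\Omega^i(X,Y)=2c\langle J_iX,Y\rangle$. Put $\rho=m-2-2kc^2$. By 1.5,
$$\operatorname{Ric}(\tilde X,\tilde X)=\rho|X|^2+2c^2\sum_i\langle J_ix,X\rangle^2,$$
$$\operatorname{Ric}(V,V)=\operatorname{Ric}_F(V,V)+c^2(m-2)\sum_i\langle Z_i,V\rangle^2 .$$
The form $\alpha^i$ is dual to a Killing field on the sphere, so $\delta\Omega^i=2(m-2)\alpha^i$, which vanishes on $D$. Hence $D$ lies in the $\rho$-eigenspace.

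The space $D^\perp$ is the sum of the horizontal lift of $j(\mathfrak z)x$ and the vertical space. The form $\operatorname{Ric}-\rho g$ is positive definite on the first summand. By (2.2), it is negative definite on the second. It is therefore non-degenerate on $D^\perp$, so $D$ is the whole $\rho$-eigenspace.

*Step 2: $D+[D,D]$ is the tangent distribution of the slices.* For sections $X,Y$ of $D$, the bracket $[X,Y]$ is tangent to the slices, and
$$\alpha^Z([X,Y])=-2c\langle j(Z)X,Y\rangle .$$
For $Z\ne0$, the skew form on the right is non-degenerate on the $(m-2)$-dimensional space $\{x,j(Z)x\}^\perp$. This space contains $D_x$, and
$$\dim D_x=m-1-k>(m-2)/2 .$$
So the form does not vanish on $D_x$. Thus no non-zero $\alpha^Z$ annihilates $[D,D]$, which proves the assertion.

*Step 3: reduction to a linear map.* By Steps 1 and 2, a local isometry preserves $D$ and locally carries slices to slices. The metric of a slice equals the round metric on $D$. It equals $1+c^2$ times the round metric on the orthogonal complement $j(\mathfrak z)x$.

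The restriction of our local isometry to the slice through $(p,a)$ therefore preserves the round metric. So it is given near $p$ by some $A\in O(m)$ with $Ap=p'$. Moreover $A(j(\mathfrak z)x)=j(\mathfrak z)Ax$ for $x$ near $p$, and hence for all $x$ by analyticity.

*Step 4: $A\in N(j)$.* Fix $W\in\mathfrak z$ and let $E=A^{-1}j(W)A$. By Step 3, for each $x\ne0$ there is a unique $Z_x\in\mathfrak z$ with $Ex=j(Z_x)x$. Put $E_x=E-j(Z_x)$. For any $y$ and small $s\neq0$,
$$E_xy=s^{-1}E_x(x+sy)\in j(\mathfrak z)(x+sy).$$
Letting $s\to0$ gives $E_xy\in j(\mathfrak z)x$. Thus $E_x$ has rank at most $k$.

It follows that $j(Z_x-Z_y)=E_y-E_x$ has rank at most $2k<m$ for all $x,y\ne0$. Since $j(Z)$ is invertible for $Z\ne0$, we get $Z_x=Z_y$. Hence $E\in j(\mathfrak z)$. ∎

**2.4 Theorem.** *For every $n\ge10$, the manifold $S^7\times T^{n-7}$ carries real analytic metrics, arbitrarily $C^\infty$-close to the product metric, such that:*

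*(a) balls of equal radius have equal volume;*

*(b) every point sounds the same;*

*(c) no non-empty open subset is locally homogeneous.*

*The manifold $S^7\times S^3\times S^3\times S^3$ carries such metrics with positive Ricci curvature.*

*Proof.* Let $k=3$ and $m=8$. Identify $\mathfrak z$ with the imaginary quaternions and $\mathbf R^8$ with $\mathbf H^2$. As in [Sz], put
$$j(Z)(u,v)=(Zu,\,vZ).$$
Let $F$ be a flat torus $T^3\times T^{n-10}$, or a product of three unit spheres $SU(2)$ with $T$ a maximal torus. Then $\kappa\le2$, so (2.2) holds for $c^2<1/3$. Theorem 2.2 gives (a) and (b).

For the standard basis of $\mathfrak z$ we have $J_1J_2J_3(u,v)=(-u,v)$. Conjugation by $A\in N(j)$ preserves squares, so it acts on $j(\mathfrak z)\cong\mathfrak z$ by an orthogonal map. It therefore multiplies $J_1J_2J_3$ by the determinant of that map, which is $\pm1$.

By Proposition 2.3, every local isometry then preserves the function $(|u|^2-|v|^2)^2$. This function is not constant on any open set, which proves (c).

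As $c\to0$, the metrics converge smoothly to the product metric. For $F=SU(2)^3$ that metric has positive Ricci curvature. ∎

**2.5 Remark.** Let $j'(Z)(u,v)=(Zu,Zv)$. The centralizer of $j'(\mathfrak z)$ in $O(8)$ is $Sp(2)$, which is transitive on $S^7$. So $M(j',c,F)$ is homogeneous. By Theorem 2.2, each manifold in Theorem 2.4 has exactly the ball volumes of a homogeneous manifold.

**2.6 Example.** Let $k=8l$ with $l\ge2$, and let $m=16^l$. The Clifford algebra on $k$ generators is the full algebra of real $m\times m$ matrices [ABS]. This gives a map $j$ of Heisenberg type whose centralizer in $O(m)$ is $\{\pm\mathrm{Id}\}$. Hence $\dim N(j)\le\dim O(k)$.

Take $F=T$ and $c$ small, so that (2.2) holds. The manifold $M(j,c,T)$ has dimension $n=16^l-1+8l$ and satisfies (a) and (b) of Theorem 2.4. By Proposition 2.3, each orbit of the local isometries lies in a submanifold of dimension at most $k(k+1)/2=O(\log^2n)$.

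## Section 3. Curvature homogeneous examples

The tensors $R,\dots,\nabla^rR$ at a point depend only on the $(r+2)$-jet of the metric there. To prove curvature homogeneity of order $r$, it therefore suffices to match these jets at any two points by a diffeomorphism.

**3.1 Notation.** Fix $r\ge0$ and let $N=2r+5$. Put
$$q(s)=(1,\cos s,\sin s,\dots,\cos (N+1)s,\sin (N+1)s)\in\mathbf R^{2N+3},$$
$$\beta(s,s')=\eta\cos(s+s')\sin^N(s-s').$$
The inner product $\langle q(s),q(s')\rangle$ depends only on $s-s'$. The function $\beta$ is antisymmetric, and it is a trigonometric polynomial of degree at most $N+1$ in each variable. So $\beta(s,s')=\langle q(s),Cq(s')\rangle$ for some matrix $C$. Choose $\eta>0$ so small that $\|C\|\le1$.

With $d=4N+6$, define curves in $\mathbf R^d$ by
$$u_1=(q,0),\qquad u_2=(Cq,(I-C^TC)^{1/2}q).$$
Then
$$\langle u_i(s),u_i(s')\rangle=\langle q(s),q(s')\rangle,\qquad\langle u_1(s),u_2(s')\rangle=\beta(s,s'). \tag{3.1}$$

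Let $M_r$ be the manifold of 1.3 with $B=\mathbf R\times\mathbf R^d$, $F=T=\mathbf R^2/\mathbf Z^2$ and $\alpha^i=\langle u_i(s),dx\rangle$. Its metric is
$$ds^2+|dx|^2+\sum_{i=1}^2\big(dz_i+\langle u_i(s),dx\rangle\big)^2 .$$
This metric descends to a real analytic metric on the torus $(2\pi\mathbf Z\times\mathbf Z^d)\backslash M_r$.

**3.2 Theorem.** *Every point of $M_r$ sounds the same. Moreover $M_r$ is curvature homogeneous of order $r$, but is not locally homogeneous. The quotient torus has the last two properties, and all of its local heat invariants are constant.*

*Proof.* For a unit vector $Z=(\mu_1,\mu_2)$, put $u_Z=\mu_1u_1+\mu_2u_2$. By (3.1) and the antisymmetry of $\beta$,
$$\langle u_Z(s),u_Z(s')\rangle=\langle q(s),q(s')\rangle .$$
Hence for each $s_0$ there is $A\in O(d)$, depending on $Z$, with $Au_Z(s)=u_Z(s+s_0)$ for all $s$. The maps $(s,x)\mapsto(s+s_0,Ax+x_0)$ preserve $\alpha^Z$ and can carry any point of $B$ to any other.

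Corollary 1.4, with $x=p$ and $x'=p'$, shows that $H_t(P,P)$ is independent of $P$. The local heat invariants are the coefficients of its expansion as $t\to0$, so they are constant.

Next, $\beta$ vanishes to order $N>2(r+2)$ on the diagonal. By (3.1), the Gram matrix of the vectors $u_i^{(l)}(s)$, for $i=1,2$ and $0\le l\le r+2$, is independent of $s$. Given $s_0$ and $s_1$, some $A\in O(d)$ therefore carries these vectors at $s_0$ to the corresponding vectors at $s_1$. The map
$$(s,x,z)\mapsto(s-s_0+s_1,\,Ax,\,z)$$
preserves the $(r+2)$-jet of the metric along $s=s_0$. Translations in $x$ and $z$ are isometries, so $M_r$ is curvature homogeneous of order $r$.

It remains to examine local isometries. Let $\sigma_1=\sum_{l=1}^{N+1}l^2$ and $\sigma_2=\sum_{l=1}^{N+1}l^4$, so that $\sigma_2<\sigma_1^2$. The vectors $u_1',u_2'$ are orthogonal with squared length $\sigma_1$. The vectors $u_1'',u_2''$ are orthogonal with squared length $\sigma_2$. Also
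$$\Omega^i=ds\wedge\langle u_i',dx\rangle,\qquad\delta\Omega^i=-\langle u_i'',dx\rangle .$$
By 1.5, $\partial_s$ is a Ricci eigenvector with eigenvalue $-\sigma_1$. On its orthogonal complement,
$$\operatorname{Ric}\ge-\tfrac12(\sigma_1+\sqrt{\sigma_2})>-\sigma_1 .$$
So a local isometry preserves $\partial_s$ up to sign.

Write $y=(x,z)$, and write the metric as $ds^2+\langle G(s)dy,dy\rangle$. A local isometry then has the form $(s,y)\mapsto(\pm s+s_0,\psi(y))$. The differential $L$ of $\psi$ satisfies $L^TG(\pm s+s_0)L=G(s)$. Hence for small $h$ the local isometry preserves the function
$$\Theta_h(s)=\operatorname{tr}\big[G(s)^{-1}G(s+h)\,G(s)^{-1}G(s-h)\big].$$

Let $U_\pm$ be the $d\times2$ matrix with columns $u_i(s\pm h)-u_i(s)$. Make the linear substitution $z_i\mapsto z_i+\langle u_i(s),x\rangle$, with $s$ fixed. Then $G(s)$ becomes the identity, and $G(s\pm h)$ becomes
$$\begin{pmatrix}I+U_\pm U_\pm^T&U_\pm\\U_\pm^T&I\end{pmatrix}.$$
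In Hilbert–Schmidt norms we obtain
$$\Theta_h(s)=d+2+|U_++U_-|^2+|U_+^TU_-|^2 .$$
By (3.1), the term $|U_++U_-|^2$ and the diagonal entries of $U_+^TU_-$ are independent of $s$. The two off-diagonal entries are, up to sign,
$$\beta(s+h,s-h)-\beta(s+h,s)-\beta(s,s-h)=\eta\cos 2s\,\sin^Nh\,\big((2\cos h)^N-2\cos h\big).$$
The coefficient of $\cos2s$ is non-zero for small $h\ne0$. Thus local isometries preserve $\cos^22s$, and $M_r$ is not locally homogeneous. ∎

Without the condition on the heat kernel, the jet argument works in much lower dimension. The closest earlier work is that of Meusers [M], who constructed homogeneous spaces with arbitrarily large Singer invariant.

**3.3 Proposition.** *For every $r\ge0$, the space $\mathbf R^{r+4}$ carries a complete real analytic metric which is curvature homogeneous of order $r$ but not locally homogeneous.*

*Proof.* Let $e_0(s),\dots,e_{r+2}(s)$ be an orthonormal frame of $\mathbf R^{r+3}$ solving the Frenet equations
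$$e_i'=-\kappa_ie_{i-1}+\kappa_{i+1}e_{i+1},$$
where
$$\kappa_0=\kappa_{r+3}=0,\qquad\kappa_1=\dots=\kappa_{r+1}=1,\qquad\kappa_{r+2}=2+\sin s .$$
The derivatives of $e_0$ of order at most $r+1$ have constant coefficients in this frame. On the other hand, $|e_0^{(r+2)}|^2$ equals $\kappa_{r+2}^2$ plus a constant.

Put $S=e_0e_0^T$, and solve $E'=SE$ with $E(0)=I$. Let
$$g=ds^2+|E(s)\,dy|^2 .$$
This metric is complete, since it is uniformly Euclidean over bounded intervals of $s$.

Let $A$ be the orthogonal map carrying the frame at $s_0$ to the frame at $s_1$. It conjugates the $(r+1)$-jet of $S$ at $s_0$ to that at $s_1$. With $L=E(s_1)^{-1}AE(s_0)$, it follows that
$$E(s_1+h)L=AE(s_0+h)+O(h^{r+3}).$$
So $(s,y)\mapsto(s-s_0+s_1,Ly)$ matches the $(r+2)$-jets of $g$, and $g$ is curvature homogeneous of order $r$.

The columns of $E^{-1}$ form an orthonormal frame of the flat slices $s=\text{const}$, parallel along $\partial_s$. In this frame the shape operator $\nabla\partial_s$ is $S$. Thus $\partial_s$ is a Ricci eigenvector with eigenvalue $-\operatorname{tr}(S'+S^2)=-1$. On its orthogonal complement the Ricci operator is $-S'-(\operatorname{tr}S)S$, whose eigenvalues are $0$ and $-(1\pm\sqrt5)/2$.

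A local isometry therefore preserves $\partial_s$ up to sign, and hence also $e_0$ up to sign. So it preserves $|\nabla_{\partial_s}^{\,r+2}e_0|^2$, which is not constant. ∎
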